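\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\on}{\operatorname}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Mor}{\on{Mor}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\eps}{\epsilon}
\newcommand{\ti}{\tilde}
\newcommand{\ol}{\overline}

\begin{document}

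\title[Gauged maps and Manin's conjecture]{Gauged maps and Manin's conjecture \\
for moduli spaces of rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Batyrev, Manin and Peyre over $\F_q(t)$ for
the moduli space of stable bundles of rank two and fixed determinant of
odd degree on a curve over $\F_q$.  The result holds in every genus at
least two and for every finite field.  Following the strategy of
quantum Witten localization \cite{gw}, we compare rational curves with
gauged maps of small area, which can be counted exactly.  A measure
rigidity argument shows that the values of these gauged maps are
equidistributed.  As an application, we obtain the conjecture for every
smooth intersection of two quadrics in $\P^5$ defined over a finite
field of odd characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

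\subsection{Manin's conjecture for moduli of bundles}

This paper establishes an asymptotic formula for the number of rational
curves of large degree on the moduli space of rank two bundles on a
curve over a finite field.  The formula is the one conjectured by
Batyrev, Manin and Peyre.  As a special case it counts the polynomial
solutions to a pair of quadratic equations in six variables.

We begin with some notation.  Let $k = \F_q$ be a finite field, $C$ a
smooth projective geometrically connected curve of genus $g \ge 2$ over
$k$, and $L$ a line bundle on $C$ of odd degree $d$.  Let $M$ denote
the moduli space of stable bundles on $C$ of rank two and determinant
$L$.  It is a fine moduli space and a smooth Fano variety of dimension
$3g-3$.  Its Picard group is infinite cyclic, and the anticanonical
class is twice the ample generator, by Ramanan \cite{ra} and, in
positive characteristic, Hoffmann \cite{ho}.  Write $\P$ for the
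projective line over $k$.  For a closed point $t$ of a curve over $k$
let $k_t$ be the residue field and $q_t = q^{\deg t}$ its cardinality.
For a closed subset $W \subset M$ let
$$ \Mor_n(M;W) = \{ f: \P \to M \ | \ \deg f^* TM = 2n, \ f(\P)
\not\subset W \} ,$$
where morphisms are defined over $k$.  This is the set of points of
$M - W$ over the function field of $\P$ with anticanonical height
$q^{2n}$.

The conjecture of Franke-Manin-Tschinkel \cite{fmt} and Batyrev-Manin
\cite{bm} predicts that, for suitable $W$, this set has on the order of
$q^{2n}$ elements.  Peyre \cite{pe:ha}, \cite{pe:dr} predicts that the
leading constant is the Tamagawa number
\begin{equation} \label{tam}
\tau(M) = \frac{q^{3g-3}}{1 - q^{-1}} \prod_{t \in \P} (1 - q_t^{-1})
\frac{\# M(k_t)}{q_t^{3g-3}} ,
\end{equation}
the product being over closed points.  See Lehmann-Tanimoto \cite{lt}
for the conjecture over function fields in general.  In that setting it
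was proved for flag varieties by Peyre \cite{pe:dr} and for toric
varieties by Bourqui \cite{bo}.  The circle method applies to complete
intersections in many variables, see Lee \cite{lee} and Browning-Vishe
\cite{bv}.  More recently Bernert-Faisant-Glas \cite{bfg} treated split
quintic del Pezzo surfaces, and Das-Lehmann-Tanimoto-Tosteson
\cite{dltt} proved a version for split quartic del Pezzo surfaces when
$q$ is large; see also Tanimoto \cite{ta}.  For moduli spaces of
bundles over the complex numbers, the irreducible components of the
spaces of rational curves were described by Castravet \cite{ca} and
Mustopa-Teixidor i Bigas \cite{mt}.  To our knowledge the asymptotic
formula was not known for any $g \ge 2$ and any $q$.

The subset to be removed is explicit.  Let $W_0 \subset M$ be the locus
of bundles $F$ with $\Hom(A,F) \neq 0$ for some line bundle $A$ {\em
defined over $k$} such that
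$$ 1 \le d - 2 \deg A \le g-1 .$$
There are finitely many such $A$, so $W_0$ is closed.  Put
$s = d - 2\deg A$.  Then $F$ is a non-split extension of $LA^{-1}(-D)$
by $A(D)$ for an effective divisor $D$ with $2 \deg D < s$.  These
extensions depend on $s + g - 2 - \deg D \le 2g-3$ parameters, so
$W_0 \neq M$.

\begin{theorem} \label{main} {\rm (Manin-Peyre formula for moduli of
bundles)} Let $k, C, L$ be as above, and let $W \subset M$ be any
proper closed subset containing $W_0$.  Then
$$ \lim_{n \to \infty} q^{-2n} \# \Mor_n(M;W) = \tau(M) > 0 .$$
Furthermore, for any finite set $T$ of closed points of $\P$, the
values $(f(t))_{t \in T}$ of the maps $f \in \Mor_n(M;W)$ become
equidistributed in $\prod_{t \in T} M(k_t)$ as $n \to \infty$.
\end{theorem}

\noindent No assumption is made on the size or characteristic of $k$.

\begin{example} {\rm (Accumulating projective spaces)}
Suppose that $d - 2 \deg A = 1$.  Every non-split extension of
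$LA^{-1}$ by $A$ is stable, and these extensions are parametrized by
$\P^{g-1}$.  Maps of degree $n$ to this projective space give on the
order of $q^{gn}$ maps of anticanonical degree $2n$ with image in
$W_0$.  So Theorem \ref{main} is false with $W$ empty.
\end{example}

\subsection{Application to intersections of quadrics}

In genus two the moduli space is an intersection of two quadrics in
$\P^5$, by Newstead \cite{ne} and Narasimhan-Ramanan \cite{nr}.  Over a
finite field of odd characteristic every smooth intersection arises in
this way.  For comparison, the work of Vishe \cite{vi} on pairs of
quadrics over $\F_q(t)$ by the circle method requires at least nine
variables, although it allows non-constant coefficients.

\begin{corollary} \label{quadrics} {\rm (Pairs of quadrics in six
variables)} Let $q$ be odd and let $X \subset \P^5$ be a smooth
complete intersection of two quadrics over $\F_q$.  As $n \to \infty$,
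the number of morphisms $\P \to X$ of degree $n$ whose image is not a
line is asymptotic to
$$ \frac{q^{2n+3}}{1 - q^{-1}} \prod_{t \in \P} (1 - q_t^{-1})
\frac{\# X(k_t)}{q_t^{3}} .$$
\end{corollary}

\subsection{Large and small area}

Our strategy is taken from the quantum Witten localization formula of
Gonz\'alez-Woodward \cite{gw}.  To count rational curves in a git
quotient, they pass to {\em gauged maps}, whose stability depends on an
area parameter.  For large area one recovers curves in the quotient, up
to corrections concentrated at points of the domain.  For small area
the principal bundle on $\P$ is trivial.  The two counts differ by
terms indexed by one-parameter subgroups.  We carry out an analogous
comparison with numbers of points in place of virtual integrals; the
theorems of \cite{gw} are not themselves used.

In the picture of Atiyah-Bott \cite{ab}, $M$ is the quotient of a space
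of connections by a gauge group, and a gauged map is a bundle on the
surface $C \times \P$; compare Dostoglou-Salamon \cite{ds} and Nesterov
\cite{nes}.  Large resp. small area corresponds to semistability on the
generic copy of $C$ resp. $\P$.  In Section \ref{gauged} we count the
gauged maps of small area, and the terms indexed by one-parameter
subgroups.  Counts of this kind on ruled surfaces are due to Yoshioka
\cite{yo} and Mozgovoy \cite{moz}.

These counts do not suffice, because the correction at a point of $\P$
depends on the value of the map there.  The main step, Theorem
\ref{equi}, is that the values of gauged maps of small area are
equidistributed at any finite set of closed points.  This is a
statement about measures on a quotient of $SL_2^m$ that are invariant
under the diagonal $SL_2$.  The necessary measure rigidity is proved in
Section \ref{measures}, in every positive characteristic, and applied
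in Section \ref{small}.  In Section \ref{adiabatic} we remove the
gauged maps with an unstable value by a sieve based on Langton's
algorithm \cite{la}.  The sieve uses a bound on line sub-bundles that
is special to rank two, and the argument gives no error term.

\section{Gauged maps} \label{gauged}

In this section we count bundles on $C \times \P$ according to their
splitting type on the generic line.  Implied constants depend only on
$C$ and $k$ unless otherwise indicated.

\subsection{Bundles on a curve}

Let $F$ be a rank two bundle on a smooth projective curve.  The {\em
index} of a line sub-bundle $A \subset F$ is $\deg(F/A) - \deg(A)$.  An
unstable bundle has a unique line sub-bundle of negative index $-s$,
and we call $s$ the {\em gap} of $F$.  Semistable bundles have gap
zero.

Let $k'$ be a finite extension of $k$ with $Q$ elements and
$C' = C \otimes k'$.  Denote by $h_{C'}$ its class number and by
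$$ Z_{C'}(z) = \frac{P_{C'}(z)}{(1-z)(1-Qz)} $$
its zeta function.  Let $\Bun(k')$ be the set of isomorphism classes of
rank two bundles on $C'$ with determinant $L$.  Give $F$ the {\em mass}
$(Q-1)/\# \Aut(F)$, so that stable bundles have mass one.  By the
Siegel formula, see Harder-Narasimhan \cite{hn}, the rank two bundles
with any fixed determinant have total mass
\begin{equation} \label{siegel}
\beta(k') = Q^{3g-3} Z_{C'}(Q^{-2}) .
\end{equation}
The extensions of a line bundle $B$ by a line bundle $A$ have total
mass
\begin{equation} \label{extmass}
\frac{\# \Ext^1(B,A)}{(Q-1) \# \Hom(B,A)} ,
\end{equation}
provided that the sub-bundle is canonically determined by the middle
term.  Hence for odd $s > 0$ the finitely many elements of $\Bun(k')$
with gap $s$ have mass
\begin{equation} \label{gapmass}
h_{C'} Q^{g-1-s}/(Q-1) .
\end{equation}
Subtracting these from \eqref{siegel} and using the functional equation
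gives
$$ \# M(k') = \frac{P_{C'}(Q) - Q^g P_{C'}(1)}{(Q-1)(Q^2-1)} .$$
This number is congruent to one modulo $Q$.  Together with the Weil
bounds we obtain
\begin{equation} \label{stableprob}
0 < \# M(k')/\beta(k') = 1 + O(Q^{-g}) .
\end{equation}

Denote by $\ell_s(F)$ the number of line sub-bundles of $F$ of index
$s$.  The following bounds are of a classical kind; compare
Lange-Narasimhan \cite{ln}.

\begin{lemma} \label{subs} {\rm (Counting line sub-bundles)}
Let $F \in \Bun(k')$ and let $s > 0$ be odd.
\begin{enumerate}
\item[(a)] $\ell_s(F) = O(Q^{s+1})$, uniformly in $F$, $s$ and $k'$.
\item[(b)] $\ell_1(F) \le 4$ if $F$ is stable, and $\ell_1(F) \le Q$
otherwise.
\item[(c)] For fixed $F$, as $s \to \infty$,
$$ Q^{-s} \ell_s(F) \to \lambda(k') := \frac{h_{C'} Q^{g-1}}{(Q-1)
\beta(k')} .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $A \neq A'$ have index $s$, then $A \to F/A'$ vanishes on a
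divisor of degree $s$.  So a sub-bundle of index $s$ is determined by
its restriction to any effective divisor of larger degree.  Taking a
multiple of a closed point of $C'$ of degree $\delta$ gives
$\ell_s(F) \le 2 Q^{s + \delta}$.  One may take $\delta = 1$ for all
but finitely many $k'$.

(b) Suppose that $F$ is stable and pass to $\ol{k}$.  Let
$A_1, A_2, \ldots$ be distinct sub-bundles of index one.  Then $A_i$
and $A_j$ agree at a single point $x_{ij}$, and
$L \cong A_i A_j(x_{ij})$.  They are not isomorphic, since otherwise a
non-zero linear combination of the two embeddings would vanish at
$x_{ij}$ and destabilize $F$.  For $j \ge 3$ we have
$$ A_1 A_2^{-1} \cong \mO(x_{2j} - x_{1j}) ,$$
and $x_{1j}$ determines $A_j$.  A non-trivial line bundle has at most
two expressions $\mO(x-y)$.  Indeed, for a second expression
$\mO(x'-y')$ the divisors $x + y'$ and $x' + y$ are distinct and
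linearly equivalent.  So $C$ is hyperelliptic, with unique
hyperelliptic involution $\iota$, and $(x',y') = (\iota y, \iota x)$.
Hence $\ell_1(F) \le 4$.

Suppose instead that $A_0 \subset F$ is destabilizing.  A sub-bundle of
index one maps non-trivially to $F/A_0$.  For degree reasons the gap is
one and the sub-bundle is a complement to $A_0$.  There are at most $Q$
complements, since the space of sections of a line bundle of degree one
has dimension at most one.

(c) Let $\ell'_s$ be the number of invertible subsheaves of $F$ of
degree $(d-s)/2$.  It vanishes for $s \ll 0$, and by Riemann-Roch
equals $h_{C'} (Q^{s+2-2g} - 1)/(Q-1)$ for $s \gg 0$.  M\"obius
inversion over effective divisors gives
$\ell_s(F) = \sum_D \mu(D) \ell'_{s - 2\deg D}$.  By dominated
convergence $Q^{-s} \ell_s(F)$ tends to
$h_{C'} Q^{2-2g}/((Q-1) Z_{C'}(Q^{-2})) = \lambda(k')$.
\end{proof}

\subsection{Elementary transformations}

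Let $S = C \times \P$, let $\pi: S \to C$ be the projection, and let
$K = k(C)$.  For a rank two bundle $E$ on $S$ define the {\em degree}
and {\em mass} by
$$ n(E) = 2 c_2(E) - c_1(E)^2/2, \qquad |E| = (q-1)/\# \Aut(E) .$$
Both are unchanged by tensoring with a line bundle.  The mass
$|\mathcal{E}|$ of a set $\mathcal{E}$ of bundles is the sum of the
masses of its elements.

\begin{definition} {\rm (Gauged maps)}
A {\em gauged map} is a rank two bundle $E$ on $S$ with
$\det E \cong L \boxtimes \mO(c)$ for some $c \in \Z$, considered up to
isomorphism and tensoring with line bundles on $\P$.  Its {\em value}
at $t \in \P$ is the restriction $E_t$ to $C \times \{ t \}$.  It is
{\em generically stable} if its value at the generic point is stable.
Its {\em splitting type} $a(E) \ge 0$ is the gap of its restriction to
the generic fiber $\P_K$ of $\pi$.
\end{definition}

Since $d$ is odd, $n(E) \equiv c \equiv a(E)$ modulo $2$.  The two
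extreme stability conditions give the sets
\begin{eqnarray*}
\cB_n &=& \{ E \ | \ n(E) = n, \ a(E) = 0 \}, \\
\cQ_n &=& \{ E \ | \ n(E) = n, \ E \text{ generically stable with
generic value outside } W \} .
\end{eqnarray*}
Generically stable gauged maps have only scalar automorphisms, and so
have mass one.  Morphisms $f: \P \to M$ correspond to gauged maps $E$
all of whose values are stable.  Grothendieck-Riemann-Roch gives
$\deg f^* TM = c_2(\on{End} E) = 2n(E)$.  Thus
\begin{equation} \label{maps}
\Mor_n(M;W) = \{ E \in \cQ_n \ | \ E_t \text{ is stable for every
closed point } t \} .
\end{equation}

Let $D \subset S$ be the fiber of either projection over a closed point
of degree $\delta$.  Let $A \subset E|_D$ be a line sub-bundle with
quotient $B$ and index $s$, computed over the residue field.  The {\em
elementary transformation} along $A$ is the bundle $E' = \ker(E \to B)$.
The normal bundle of $D$ is trivial, so there is an exact sequence
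$$ 0 \to B \to E'|_D \to A \to 0 .$$
Transforming $E'$ along $B$ gives $E(-D)$.  So $(E,A) \mapsto (E',B)$
is an equivalence from pairs of index $s$ to pairs of index $-s$.  We
have $\det E' = (\det E)(-D)$ and $c_2(E') = c_2(E) - \delta \deg A$,
and hence
\begin{equation} \label{change}
n(E') = n(E) + s \delta .
\end{equation}

\subsection{Counting by splitting type}

Suppose that $a = a(E) \ge 1$, and normalize $E$ so that its
restriction to $\P_K$ is $\mO(a) \oplus \mO$.  The first summand
extends to a unique saturated subsheaf $A \boxtimes \mO(a) \subset E$,
where $A$ is a line bundle on $C$ defined over $k$.  We say that $E$
has {\em type} $(a,s)$, where $s = d - 2 \deg A$.  If $E$ is
generically stable then $s \ge 1$.  If $E \in \cQ_n$ then $s \ge g$, by
the definition of $W_0$.

\begin{proposition} \label{count} {\rm (Masses of the strata,
cf. \cite{yo}, \cite{moz})} We have
\begin{equation} \label{smallseries}
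\sum_{j} |\cB_{2j}| u^j = \beta(k) \prod_{b \ge 1}
\frac{Z_C(q^{2b+1}u^b)}{Z_C(q^{2b-1}u^b)} .
\end{equation}
A gauged map of type $(a,s)$ has degree $as + 2j$ for some $j \ge 0$,
and those with given $j$ have mass
\begin{equation} \label{stratum}
\frac{h_C}{q-1} q^{(a+1)(s+g-1)} e_j, \qquad \text{where} \quad
\sum_{j \ge 0} e_j u^j = \prod_{b \ge 1}
\frac{Z_C(q^{2b}u^b)}{Z_C(q^{2b-2}u^b)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $E$ restrict to $\mO(a) \oplus \mO$ on $\P_K$, with $a \ge 0$.  On
the fiber over a closed point $x \in C$ it restricts to
$\mO(a+b) \oplus \mO(-b)$ for some $b \ge 0$, and $b = 0$ for all but
finitely many $x$.  If $b > 0$, replace $E$ by
$E' = \ker(E \to \mO(-b))$.  By \eqref{change} the degree drops by
$(a + 2b) \deg x$.  The new restriction to the fiber has $\mO(-b)$ as a
sub-bundle, so the new value of $b$ is at most the old one.  The length
at $x$ of the torsion sheaf $R^1 \pi_* E(-1)$ drops by $b$.  So the
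process ends with a canonical subsheaf $E^0 \subset E$ that restricts
to $\mO(a) \oplus \mO$ on every fiber.

Conversely, $E$ is recovered from $E^0$ by choosing, at finitely many
points $x$, a finite chain of sub-bundles $\mO(-b_1), \mO(-b_2),
\ldots$ with $1 \le b_1 \le b_2 \le \ldots$.  Each lies in the
restriction to the fiber of the bundle produced by the previous step.
This correspondence respects automorphism groups.  Put $Q = q_x$.
Sub-bundles $\mO(-b) \subset \mO(a+b') \oplus \mO(-b')$ are pairs of
binary forms of degrees $a+b+b'$ and $b-b'$ without common zero, up to
scale.  Their number is $Q^{a+2b+1} - Q^{a+2b-1}$ if $b' < b$, and
$Q^{a+2b+1}$ if $b' = b$.  Give each step the weight $w u_x^b$, where
$u_x = u^{\deg x}$.  The generating function for chains at $x$ is then
\begin{equation} \label{local}
\prod_{b \ge 1} \left( 1 + \frac{(Q^{a+2b+1} - Q^{a+2b-1}) w u_x^b}{1 -
Q^{a+2b+1} w u_x^b} \right) = \prod_{b \ge 1} \frac{1 - Q^{a+2b-1} w
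u_x^b}{1 - Q^{a+2b+1} w u_x^b} .
\end{equation}
The determinant of $E^0$ is $L(-\Delta) \boxtimes \mO(a)$, where the
divisor $\Delta$ records the number of steps at each point.

If $a = 0$ then $E^0$ is pulled back from $C$ and has degree zero.  For
each $\Delta$ these bundles have mass $\beta(k)$.  Taking $w = 1$ in
\eqref{local} gives \eqref{smallseries}.

If $a \ge 1$ then $A \boxtimes \mO(a)$ maps to zero in $\mO(-b)$ at
each step.  So $E^0$ is an extension of
$LA^{-1}(-\Delta) \boxtimes \mO$ by $A \boxtimes \mO(a)$, and has degree
$a(s - \deg \Delta)$.  It follows that $n(E) = as + 2j$, where $j$ is
the sum of $b \deg x$ over all steps.  The relevant group $\Ext^2$
vanishes, and there are $h_C$ choices for $A$.  By \eqref{extmass} the
bundles $E^0$ have mass
$$ \frac{h_C}{q-1} q^{(a+1)(s - \deg \Delta + g - 1)} .$$
Taking $w = Q^{-a-1}$ in \eqref{local} gives \eqref{stratum}.
\end{proof}

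We say that $E \in \cB_n$ has a {\em simple jump} at $x$ if its chain
at $x$ consists of one step with $b = 1$.  Denote by
$\cB_n^x \subset \cB_n$ the set of gauged maps whose chain at $x$ is
empty, that is, which are trivial on the fiber over $x$.  Let
\begin{equation} \label{kappa}
\kappa = \beta(k) \rho, \qquad \rho = \lim_{z \to 1/q} (1 - qz) Z_C(z)
= \frac{h_C q^{1-g}}{q-1} .
\end{equation}

\begin{corollary} \label{smallcount} {\rm (Gauged maps of small area)}
Let $n \to \infty$ through even values.
\begin{enumerate}
\item[(a)] $q^{-2n} |\cB_n| \to \kappa$, and
$|\cB_n^x|/|\cB_n| \to 1 - q_x^{-1}$ for each $x$.
\item[(b)] For any finite set $\Sigma \subset C$, the elements of
$\cB_n$ with no simple jump outside $\Sigma$ have mass $o(q^{2n})$.
\item[(c)] Let $t_0 \in \P(k)$ and $F \in \Bun(k)$.  The elements
$E \in \cB_n^x$ with $E_{t_0} \cong F$ have mass exactly
$|\cB_n^x| (q-1)/(\beta(k) \# \Aut F)$.
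\end{enumerate}
\end{corollary}

\begin{proof}
(a) In the disk $|u| < q^{-3}$ the only singularity of
\eqref{smallseries} is the simple pole of $Z_C(q^3 u)$ at $u = q^{-4}$.
At that point the remaining factors telescope to one.  The series for
$\cB_n^x$ is obtained by dividing by \eqref{local} with $a = 0$,
$w = 1$.  This factor has no zeros or poles in the disk, and equals
$(1 - q_x^{-1})^{-1}$ at $u = q^{-4}$.

(b) Outside $\Sigma$ we delete the linear term from \eqref{local}.  The
resulting factor is $1 + O(q_x^6 |u_x|^2)$, so the product converges
for $|u| < q^{-7/2}$.

(c) An isomorphism $E_{t_0} \cong F$ identifies $E$ with $\pi^* F$ over
$\P_K$.  A gauged map with such an isomorphism therefore amounts to a
choice, for each closed point $y \in C$, of an extension of this bundle
over $\on{Spec}(\mO_{C,y}) \times \P$ that agrees with $F$ along $t_0$.
The extension must be $\pi^* F$ for almost all $y$, including $x$.  The
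degree is a sum of local contributions, and $F$ is locally trivial.  So
the number of choices of degree $n$ is independent of $F$.  The mass in
question is thus proportional to $1/\# \Aut F$, and \eqref{siegel}
determines the constant.
\end{proof}

\begin{corollary} \label{bounds} {\rm (Bounds for the other strata)}
\begin{enumerate}
\item[(a)] Generically stable gauged maps have non-negative degree.
For fixed $a$, the number with degree $n$ and splitting type $a$ is
$O_a(q^{2n})$.
\item[(b)] The number of $E \in \cQ_n$ with $a(E) \ge 2$ is
$o(q^{2n})$.
\item[(c)] $\# \cQ_n = O(q^{2n})$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the disk $|u| < q^{-5/2}$ the series $\sum e_j u^j$ has only a
simple pole at $q^{-3}$, so $e_j = O(q^{3j})$.  For $n = as + 2j$ the
mass \eqref{stratum} is therefore
$$ O( q^{2n - (a-1)(s-g+1) - j} ) .$$
Summing over $j$ with $s \ge 1$ gives (a) for $a \ge 1$, and the case
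$a = 0$ follows from \eqref{smallseries}.  If $a \ge 2$ and $s \ge g$
then $(a-1)(s-g+1) + j \ge n/2g$.  There are at most $n^2$ pairs
$(a,s)$, which proves (b).  Part (c) follows from (a) and (b).
\end{proof}

\section{Invariant measures} \label{measures}

In this section we prove two facts about measures invariant under a
diagonally embedded $SL_2$.  The first is a case of Ratner's measure
classification.  Its proof uses her method of polynomial divergence
\cite{rat}, in the form given by Einsiedler \cite{ei}; see
Einsiedler-Ghosh \cite{eg} for general results in large characteristic.
The second is a case of the linearization estimates of Dani-Margulis
\cite{dm} and Mozes-Shah \cite{ms}.  We include proofs because we need
every characteristic and arbitrarily many factors.

\subsection{Polynomial divergence}

Let $\KK$ be a local field of positive characteristic, with ring of
integers $\OO$, residue field of cardinality $Q \ge 3$, and normalized
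absolute value.  Let
$$ G = SL_2(\KK)^m, \quad G_0 = SL_2(\OO)^m, \quad Y = \Gamma
\backslash G ,$$
where $\Gamma$ is a discrete subgroup.  Let $H \cong SL_2(\KK)$ be the
diagonal subgroup.  For a partition $I$ of $\{ 1,\ldots, m \}$ let
$H_I$ be the subgroup of elements whose coordinates agree on each
block.  Choose one index in each block, and let $N_I$ be the normal
subgroup on which the chosen coordinates are trivial.  Then
$G = H_I \ltimes N_I$.  An $H_I$-orbit in $Y$ is {\em periodic} if it
carries an $H_I$-invariant probability measure, and {\em proper} if
$H_I \neq G$.

Write $\| \cdot \|$ for the maximum of the absolute values of the
matrix entries.  For a subgroup $J \subset G$ and $0 < \delta \le 1$
let $J(\delta) = \{ v \in J \ | \ \| v - 1 \| \le \delta \}$.  Let
$U = \{ u(s) \ | \ s \in \KK \}$ resp. $U^-$ be the upper resp. lower
unipotent subgroup of $H$.  Every statement below about $U$ has an
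analog for $U^-$.  An element $v \neq 1$ with $\| v - 1 \| < 1$ is not
central, so it fails to commute with $U$ or with $U^-$.  Put
$v(s) = u(-s) v u(s)$.

\begin{lemma} \label{diverge} {\rm (Divergence of nearby orbits)}
Let $\delta < 1$, and suppose that $v \in G(\delta)$ does not commute
with $U$.  There is a largest integer $j = j(v) \ge 0$ such that
$v(s) \in G_0$ for all $s$ in the ball $|s| \le Q^j$.  On this ball:
\begin{enumerate}
\item[(a)] the entries of $v(s) - 1$, other than the upper right ones,
have absolute value at most $\delta^{1/2}$;
\item[(b)] for any $\eta > 0$, the proportion of $s$ with
$\| v(s) - 1 \| \le \eta$ is at most $2 Q \eta^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the $i$-th coordinate of $v$ has entries $a_i, b_i, c_i, d_i$, then
that of $v(s)$ is
$$ \begin{pmatrix} a_i - s c_i & b_i + s(a_i - d_i) - s^2 c_i \\ c_i &
d_i + s c_i \end{pmatrix} .$$
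Since $Q \ge 3$, the maximum absolute value on $\OO$ of a polynomial of
degree at most two is that of its largest coefficient.  So for
$j \ge 0$ the condition on $j$ is
$$ \max_i \max( |a_i - d_i| Q^j, |c_i| Q^{2j} ) \le 1 .$$
The left side is non-zero by hypothesis, so $j(v)$ exists.  Part (a)
follows from $|s c_i|^2 \le |c_i| \le \delta$.

For (b), rescale the ball to $\OO$.  By maximality of $j$, some upper
right entry has a coefficient of absolute value greater than $Q^{-2}$.
Over $\ol{\KK}$ it factors as
$c (\alpha_1 s - \beta_1)(\alpha_2 s - \beta_2)$, with $|c| > Q^{-2}$
and $\max(|\alpha_l|,|\beta_l|) = 1$.  We may assume that
$Q \eta^{1/2} < 1$.  Where the entry has absolute value at most $\eta$,
we have $|\alpha_l s - \beta_l| \le Q \eta^{1/2}$ for some $l$.  This
forces $|\alpha_l| = 1$, and confines $s$ to a set of diameter, hence
measure, at most $Q \eta^{1/2}$.
\end{proof}

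For $j \ge 0$ denote by $A_j$ the operator of averaging over the
compact group $U_j = \{ u(s) \ | \ |s| \le Q^j \}$.  For a Borel set
$\Omega \subset Y$ and $0 < \eps < 1$ let
$$ B(\Omega,\eps) = \{ y \in Y \ | \ A_j 1_\Omega(y) < \eps \text{ for
some } j \ge 0 \} ,$$
and define $B^-(\Omega,\eps)$ in the same way using $U^-$.  Any
$H$-invariant probability measure $\mu$ satisfies the maximal
inequalities
\begin{equation} \label{maximal}
\mu(\Omega \cap B(\Omega,\eps)) \le \eps, \qquad \mu(B(\Omega,\eps))
\le \mu(Y - \Omega)/(1-\eps) .
\end{equation}
To see this, first allow only $j \le j_0$, and divide $B$ into pieces
according to the largest such $j$ with $A_j 1_\Omega < \eps$.  The
$j$-th piece is $U_j$-invariant, so $\Omega$ fills at most a fraction
$\eps$ of it.  Letting $j_0 \to \infty$ gives
$\mu(\Omega \cap B) \le \eps \mu(B)$, which implies both inequalities.

\subsection{Classification}

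\begin{proposition} \label{classify} {\rm (Ergodic measures)}
Every $H$-invariant ergodic probability measure $\nu$ on $Y$ is the
invariant measure on a periodic $H_I$-orbit, for some partition $I$.
\end{proposition}

\begin{proof}
Let $J \supset H$ be the stabilizer of $\nu$ in $G$, and $\ol{J}$ its
image in $PSL_2(\KK)^m$.  Put $i$ and $i'$ in the same block of $I$ if
the corresponding coordinates agree on $\ol{J}$.  For $i,i'$ in
different blocks, the projection of $\ol{J}$ to these two factors
properly contains the diagonal.  Since $PSL_2(\KK)$ is simple, this
projection is surjective.  A subgroup of a finite product of perfect
groups that surjects onto each pair of factors is the whole product, as
one sees by taking iterated commutators.  So $J$ and $H_I$ agree modulo
the center.  Passing to commutator subgroups gives
\begin{equation} \label{stab}
H_I \subset J \subset H_I \cdot \{ \pm 1 \}^m .
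\end{equation}
If some $H_I$-orbit has positive measure then, by ergodicity, it has
full measure and we are done.  Suppose that every $H_I$-orbit has
measure zero.

By the Mautner phenomenon \cite[Chapter II]{mar}, a vector in a unitary
representation of $SL_2(\KK)$ that is fixed by $U$ is fixed by the
whole group.  So $U$ and $U^-$ act ergodically.  Call $y$ {\em generic}
if $A_j \phi(y) \to \int \phi \, d\nu$ for every locally constant
compactly supported function $\phi$, and likewise for $U^-$.  By the
reverse martingale theorem almost every point is generic.  Choose a
compact set $\Omega$ of generic points with $\nu(\Omega) > 7/8$.  By
\eqref{maximal}, the complement $\Omega'$ of
$B(\Omega,3/4) \cup B^-(\Omega,3/4)$ has positive measure.

We claim that there are pairs $y, yv \in \Omega'$ with
$v \in N_I - \{ 1 \}$ arbitrarily close to the identity.  Choose $y_0$
and $\delta < 1$ so that $(v,l) \mapsto y_0 v l$ embeds
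$N_I(\delta) \times H_I(\delta)$ as an open set meeting $\Omega'$ in
positive measure.  By \eqref{stab}, in these coordinates $\nu$ is the
product of a measure on $N_I(\delta)$ with Haar measure.  The first
factor has no atoms, by our supposition.  By Fubini's theorem there is
an $l$ such that $y_0 v l \in \Omega'$ for infinitely many $v$.  The
claim follows because $N_I(\delta)$ is compact and $N_I$ is normal.

Take a sequence of such pairs with $v \to 1$.  After passing to a
subsequence, and possibly exchanging $U$ with $U^-$, no $v$ commutes
with $U$.  Fix $\eta > 0$ with $2 Q \eta^{1/2} < 1/2$.  By Lemma
\ref{diverge}(b) and the definition of $\Omega'$, for each pair there
is an $s$ with $|s| \le Q^{j(v)}$ such that
$$ y u(s) \in \Omega, \qquad y v u(s) = y u(s) v(s) \in \Omega, \qquad
\| v(s) - 1 \| > \eta .$$
By compactness we may pass to a limit.  We obtain points
$z, zw \in \Omega$ with $w \in N_I - \{ 1 \}$.  By Lemma
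\ref{diverge}(a) every coordinate of $w$ is upper unipotent, so $w$
commutes with $U$.  Since $z$ and $zw$ are both generic, $w$ preserves
$\nu$.  By \eqref{stab}, $w$ is central.  But a non-trivial unipotent
element is not central, a contradiction.
\end{proof}

\subsection{Neighborhoods of periodic orbits}

\begin{proposition} \label{avoid} {\rm (Non-concentration)}
Let $Y' \subset Y$ be a periodic $H_I$-orbit and $\Omega \subset Y$ a
compact $G_0$-invariant set.  There is a constant $c$ such that, for
every $H$-invariant probability measure $\mu$ and every
$0 < \delta < 1$,
$$ \mu( \Omega \cap Y' N_I(\delta)) \le \mu(Y') + c \delta^{1/4} .$$
\end{proposition}

\begin{proof}
Let $H$ act on $\ti{Y} = Y' \times N_I$ by $(z,v) h = (zh, h^{-1}vh)$.
The map $(z,v) \mapsto zv$ is an equivariant covering of $Y$ with
countable fibers.  Summing over the fibers lifts $\mu$ to an
$H$-invariant measure $\ti{\mu}$ on $\ti{Y}$.  Let $\ti{\Omega}$ be the
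part of $Y' \times N_I(1)$ lying over $\Omega$.

The set $\Omega$ is a finite union of $G_0$-orbits, so the stabilizers
in $G_0$ of its points have bounded order.  Hence the $H_I(1)$-orbits
in $Y' \cap \Omega$ have volume bounded below, and there are finitely
many of them.  For each such orbit, the fibers of
$z H_I(1) \times N_I(1) \to z G_0$ have at most as many elements as the
stabilizer of $z$ in $G_0$.  It follows that
$\ti{\mu}(\ti{\Omega}) \le c_0$ for a constant $c_0$ independent of
$\mu$.

Put $\eps = \delta^{1/4}$.  Let $R$ be the set of $(z,v)$ such that
$v \in N_I(\delta)$ does not commute with $U$ and
$zv \in \Omega - B(\Omega,\eps)$.  For $j \ge 0$ let $V_j$ be the set
of $(z,v)$ for which $j$ is the largest integer such that
$v(s) \in G_0$ whenever $|s| \le Q^j$.  The sets $V_j$ are disjoint,
lie in $Y' \times N_I(1)$, and cover $R$.  Each $V_j$ is
$U_j$-invariant.  On a $U_j$-orbit in $V_j$ that meets $R$ we have
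$$ A_j 1_R \le 2 Q \delta^{1/2}, \qquad A_j 1_{\ti{\Omega}} \ge \eps $$
by Lemma \ref{diverge}(b) and the definition of $B(\Omega,\eps)$.
Integrating over $V_j$ and summing over $j$ gives
$$ \ti{\mu}(R) \le 2 Q \delta^{1/2} \eps^{-1} \ti{\mu}(\ti{\Omega}) \le
2 Q c_0 \delta^{1/4} .$$
The same bound holds for the set $R^-$ defined using $U^-$.  A point of
$\Omega \cap Y' N_I(\delta)$ outside $Y'$ lies in the image of
$R \cup R^-$, or else in $B(\Omega,\eps) \cup B^-(\Omega,\eps)$.  The
result now follows from \eqref{maximal}.
\end{proof}

\section{Equidistribution for small area} \label{small}

In this section we determine the distribution of the values of the
gauged maps in $\cB_n$.  For a closed point $t \in \P$, the Siegel
formula gives a probability measure
$$ p_t(F) = \frac{q_t - 1}{\beta(k_t) \# \Aut(F)} $$
on $\Bun(k_t)$.  For a finite set $T$ of closed points let $p_T$ be the
product measure on $\Bun(T) = \prod_{t \in T} \Bun(k_t)$.  Write
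$E_T = (E_t)_{t \in T}$.

\begin{theorem} \label{equi} {\rm (Equidistribution of values)}
For any $T$ and any $F \in \Bun(T)$, as $n \to \infty$ through even
values,
$$ q^{-2n} | \{ E \in \cB_n \ | \ E_T \cong F \} | \to \kappa \, p_T(F)
.$$
\end{theorem}

\subsection{Framings}

We may enlarge $T$: the total masses converge by Corollary
\ref{smallcount}(a), so the limit for each $F$ gives the limit for any
subset of $\Bun(T)$.  We therefore assume that $T$ contains a rational
point $t_0$.  View $T$ as a reduced subscheme of degree $m$, with
splitting field $k'$ and points $t_1,\ldots,t_m \in \P(k')$.

Choose a closed point $x \in C$ with $q_x \ge 3$ whose residue field
contains $k'$.  Such points exist with arbitrarily large degree.  Let
$\KK$ be the completion of $K$ at $x$, and fix an embedding of $k'$ in
its ring of integers $\OO$.  Then $K' = K \otimes_k k'$ is a subfield
of $\KK$, and evaluation at the $t_i$ gives
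$$ \mO(T) \otimes_k \KK \cong \KK^m .$$
Let $C^\circ = C - \{ x \}$, and fix a trivialization of $L$ on a
Zariski neighborhood of $x$.

By a {\em framed} bundle on $C \times T$ resp. $C \times \P$ we mean a
rank two bundle with the following data: an isomorphism of its
determinant with the pull-back of $L$, and a compatible trivialization
over $\on{Spec}(\OO) \times T$ resp. $\on{Spec}(\OO) \times \P$.

On the affine curve $C^\circ \times T$ every rank two bundle with
determinant $L$ is isomorphic to $\mO \oplus L$, compatibly with
determinants.  Let $\Gamma$ be the group of automorphisms of the latter
with determinant one.  It is a discrete subgroup of $G = SL_2(\KK)^m$.
Gluing identifies $Y = \Gamma \backslash G$ with the set of isomorphism
classes of framed bundles on $C \times T$.  The volume of a $G_0$-orbit
is inversely proportional to the number of automorphisms with
determinant one of the underlying bundle.  So by \eqref{siegel} the
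space $Y$ has a $G$-invariant probability measure $\nu_T$, and the
image of $\nu_T$ in $\Bun(T)$ is $p_T$.  The fibers of $Y \to \Bun(T)$
are compact and open.

Normalize each $E \in \cB_n^x$ so that $\det E \cong L \boxtimes \mO$.
Near the fiber over $x$ we have $E = \pi^* \pi_* E$.  So a
trivialization of $E$ over $\on{Spec}(\OO) \times \P$ is a basis of the
completed stalk of $\pi_* E$.  The group $H = SL_2(\KK)$ acts on framed
elements of $\cB_n^x$ by changing this basis and regluing.  The action
preserves the degree, since the chains at the other points of $C$ are
unchanged.  The stabilizer of a framed bundle consists of automorphisms
of $\pi_* E$ over $C^\circ$, and is therefore discrete.

Normalize Haar measure on the unimodular group $H$ so that $SL_2(\OO)$
has volume one.  It induces an $H$-invariant measure on each orbit, for
which the framed bundles lying over $E$ have total measure $|E|$.
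Restriction to $C \times T$ is $H$-equivariant.  For large even $n$ we
push forward, divide by $|\cB_n^x|$, and obtain an $H$-invariant
probability measure $\mu_n$ on $Y$.  Its image in $\Bun(T)$ is the
distribution of $E_T$ for $E \in \cB_n^x$.

\subsection{Periodic orbits}

\begin{lemma} \label{periodic} {\rm (Periodic orbits are rarely hit)}
There are countably many proper periodic orbits $Y' \subset Y$.  Each
satisfies $\mu_n(Y') \to 0$.
\end{lemma}

\begin{proof}
Write $Y' = \Gamma \sigma H_I$ with
$\sigma = (\sigma_1,\ldots,\sigma_m)$.  Then
$\Lambda = \Gamma \cap \sigma H_I \sigma^{-1}$ is a lattice in
$\sigma H_I \sigma^{-1}$.  Each coordinate defines a representation
$\Lambda \to SL_2(K')$, and we claim that it is absolutely irreducible.
Otherwise $\Lambda$ would fix a point of the projective line over a
finite extension of $\KK$.  Pushing forward the invariant measure on
$\sigma H_I \sigma^{-1}/\Lambda$ would give an $SL_2(\KK)$-invariant
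probability measure on that line.  Invariance under diagonal matrices
forces such a measure to be supported on $\{ 0, \infty \}$, which is
impossible.

Let $i \neq j$ lie in the same block.  The matrix
$\sigma_j \sigma_i^{-1}$ intertwines the $i$-th and $j$-th
representations of $\Lambda$.  By Schur's lemma it is a scalar multiple
of some $\theta \in GL_2(K')$.  Its determinant is one, so it lies in a
fixed countable set.  These matrices determine the coset $\sigma H_I$,
which proves the first claim.

Fix such $i,j$.  Choose a finite set $\Sigma \subset C$ containing $x$,
away from which $\theta$ is an automorphism of $\mO \oplus L$ over
$C \otimes k'$.  Any $E \in \cB_n^x$ is trivial on $\P_K$.  So the
generic fibers of $E_{t_i}$ and $E_{t_j}$ are canonically identified.
If a framing of $E$ maps to $\Gamma \sigma' \in Y$, then the matrix of
this identification is $\sigma'_j (\sigma'_i)^{-1}$.  If
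$\Gamma \sigma' \in Y'$, this matrix is a scalar multiple of
$\gamma_j \theta \gamma_i^{-1}$ for some $\gamma \in \Gamma$.  Thus
$E_{t_i}$ and $E_{t_j}$ define homothetic lattices at every point of
$C \otimes k'$ not lying over $\Sigma$.

Suppose now that $E$ has a simple jump at $y$.  Near the fiber $D$ over
$y$, the bundle $E(-D)$ is the elementary transformation of $\mO^2$
along a sub-bundle $\mO(-1) \subset \mO^2|_D$.  The fibers of this
sub-bundle at $t_i$ and $t_j$ are different lines.  So at a point above
$y$ we obtain two different sublattices of colength one in the same
lattice, and these are not homothetic.  Hence a gauged map with a
framing that maps to $Y'$ has no simple jump outside $\Sigma$.  The
second claim follows from Corollary \ref{smallcount}.
\end{proof}

\subsection{The limiting measure}

\begin{proof}[Proof of Theorem \ref{equi}]
Let $\nu$ be a vague limit of a subsequence of the $\mu_n$.  It is an
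$H$-invariant measure of total mass at most one.  Let $Y'$ be a proper
periodic $H_I$-orbit and $\Omega$ a compact $G_0$-invariant set.  The
set $\Omega \cap Y' N_I(\delta)$ is open.  So Proposition \ref{avoid}
and Lemma \ref{periodic} give $\nu(\Omega \cap Y') \le c \delta^{1/4}$
for every $\delta$.  Thus the union of the proper periodic orbits has
$\nu$-measure zero.  By Proposition \ref{classify} almost every ergodic
component of $\nu$ is $G$-invariant.  Hence $\nu = \alpha \nu_T$ for
some $\alpha \le 1$.

We show that $\alpha = 1$.  Let $Y^{\on{st}} \subset Y$ be the open and
closed set where the bundle at $t_0$ is stable.  By Corollary
\ref{smallcount}(c) and \eqref{stableprob},
\begin{equation} \label{stmass}
\mu_n(Y^{\on{st}}) = \# M(k)/\beta(k) = \nu_T(Y^{\on{st}}) > 0 .
\end{equation}
Suppose that $E \in \cB_n$ is stable at $t_0$ and that $E_t$ has gap
$s > 0$ for some $t \in T$.  Let $E'$ be the elementary transformation
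along the destabilizing sub-bundle of $E_t$.  Then $E'$ is generically
stable, has degree $n - s \deg t$, and has splitting type at most
$\deg t$.  Moreover $E$ is determined by $E'$ and a sub-bundle of
$E'_t$ of index $s$.  By Corollary \ref{bounds}(a) and Lemma
\ref{subs}(a), the number of such $E$ is
$$ O_t( q^{2n} q_t^{-2s} q_t^{s+1} ) = O_t( q^{2n} q_t^{-s}) .$$
Bundles of bounded gap are finite in number.  So the restrictions of
the $\mu_n$ to $Y^{\on{st}}$ form a tight family, and \eqref{stmass}
gives $\alpha = 1$.

We have shown that $\mu_n \to \nu_T$.  Therefore the proportion, by
mass, of $E \in \cB_n^x$ with $E_T \cong F$ tends to $p_T(F)$.  By
Corollary \ref{smallcount}(a), the corresponding proportion in $\cB_n$
has upper and lower limits within $q_x^{-1}$ of $p_T(F)$.  Since $q_x$
may be taken arbitrarily large, the theorem follows.
\end{proof}

\section{The adiabatic limit} \label{adiabatic}

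In this section we prove the results stated in the introduction.  We
first transfer Theorem \ref{equi} to the large area limit, in both
parities of the degree, and then remove the unstable values.

\subsection{Equidistribution for large area}

Let $t \in \P$ be a closed point and $s > 0$ odd.  Elementary
transformations at $t$ do not change the generic value.  So by
\eqref{change} they give a bijection
\begin{multline} \label{hecke}
\{ (E,A) \ | \ E \in \cQ_n, \ A \subset E_t \text{ of index } s \} \\
\cong \{ E' \in \cQ_{n + s \deg t} \ | \ E'_t \text{ has gap } s \} ,
\end{multline}
which preserves the values at all other points.

\begin{proposition} \label{large} {\rm (Values of generically stable
gauged maps)} For any $T$ and any $F \in \Bun(T)$, as $n \to \infty$,
$$ q^{-2n} \# \{ E \in \cQ_n \ | \ E_T \cong F \} \to \kappa \, p_T(F)
.$$
\end{proposition}

\begin{proof}
First let $n$ be even.  By Corollary \ref{bounds}(b), the set
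$\cQ_n - \cB_n$ has mass $o(q^{2n})$.  An element of $\cB_n$ with a
single value in $M - W$ belongs to $\cQ_n$.  So for any closed point
$t$, Theorem \ref{equi} gives
$$ \limsup_{n} q^{-2n} |\cB_n - \cQ_n| \le \kappa \left( 1 -
\frac{\# (M - W)(k_t)}{\beta(k_t)} \right) .$$
The right side tends to zero as $\deg t \to \infty$, by
\eqref{stableprob} and the inequality $\dim W < 3g-3$.  The even case
now follows from Theorem \ref{equi}.

Now let $n$ be odd.  Fix a closed point $t \notin T$ of odd degree, and
put $Q = q_t$ and $\lambda = \lambda(k_t)$.  For fixed odd $s > 0$ the
degree $n + s \deg t$ is even.  Apply the even case, at the points
$T \cup \{ t \}$, to the right side of \eqref{hecke}.  Using
\eqref{gapmass} we obtain
\begin{equation} \label{weighted}
\lim_{n} q^{-2n} \sum_{E \in \cQ_n, \, E_T \cong F} Q^{-s} \ell_s(E_t)
= \kappa \, p_T(F) \, Q^{s} \frac{h_{C \otimes k_t}
Q^{g-1-s}}{(Q-1)\beta(k_t)} = \kappa \, p_T(F) \lambda .
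\end{equation}

It remains to remove the weights.  By \eqref{hecke}, Lemma
\ref{subs}(a) and Corollary \ref{bounds}(c), the number of
$E \in \cQ_n$ for which $E_t$ has gap greater than $r$ is
$O_t(q^{2n} Q^{-r})$.  By Lemma \ref{subs}, the weights
$Q^{-s} \ell_s(E_t)$ are bounded uniformly in $s$ and $E$.  As
$s \to \infty$ they tend to $\lambda$ on the finitely many bundles of
gap at most $r$.  Since $r$ is arbitrary,
$$ \lim_{s \to \infty} \limsup_n q^{-2n} \sum_{E \in \cQ_n} | Q^{-s}
\ell_s(E_t) - \lambda | = 0 .$$
Together with \eqref{weighted} and $\lambda > 0$, this proves the odd
case.
\end{proof}

\begin{remark}
The constant for odd $n$ can be checked against Proposition
\ref{count}.  The product in \eqref{stratum} telescopes at $u = q^{-4}$
to $Z_C(q^{-2})$.  So the gauged maps of degree $n$ and splitting type
one have mass exactly
$$ \frac{h_C}{q-1} q^{2(n+g-1)} \sum_j e_j q^{-4j} = \kappa q^{2n} .$$
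\end{remark}

\subsection{Removing unstable values}

\begin{lemma} \label{tail} {\rm (Uniform sieve estimate)}
For all $n$ and all closed points $t$,
$$ \# \{ E \in \cQ_n \ | \ E_t \text{ is unstable} \} = O(q^{2n}
q_t^{-2}) .$$
\end{lemma}

\begin{proof}
By Corollary \ref{bounds}(c) we may assume that $Q = q_t$ is large.
Starting from $E$, repeatedly apply the elementary transformation along
the destabilizing sub-bundle at $t$.  The degree drops at each step and
remains non-negative by Corollary \ref{bounds}(a).  So after $l \ge 1$
steps we reach a gauged map $E^0$ that is stable at $t$.  By
\eqref{hecke}, $E$ is recovered from $E^0$ by successive choices of
sub-bundles of positive odd indices $s_1,\ldots,s_l$, and
$$ E^0 \in \cQ_{n - (s_1 + \ldots + s_l) \deg t} .$$
Let $\ol{\ell}_s$ resp. $\ol{\ell}_s^{\on{st}}$ be the maximum of
$\ell_s(F)$ over all resp. all stable $F \in \Bun(k_t)$.  By Lemma
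\ref{subs}(a) for $s \ge 3$ and Lemma \ref{subs}(b) for $s = 1$,
$$ \omega := \sum_{s} \ol{\ell}_s Q^{-2s} = O(Q^{-1}), \qquad
\omega^{\on{st}} := \sum_{s} \ol{\ell}_s^{\on{st}} Q^{-2s} =
O(Q^{-2}) .$$
By Corollary \ref{bounds}(c), the number of $E$ is at most a constant
times
$$ q^{2n} \omega^{\on{st}} \sum_{l \ge 1} \omega^{l-1} = O(q^{2n}
Q^{-2}) . $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T$ and $F \in \prod_{t \in T} M(k_t)$.  Let $T_r$ be the set of
closed points of degree at most $r$, where $r$ is large enough that
$T \subset T_r$.  Consider the elements of $\cQ_n$ with $E_T \cong F$
that are stable at every point of $T_r$.  By Proposition \ref{large},
their number divided by $q^{2n}$ tends to
$$ \kappa \prod_{t \in T_r} \frac{\# M(k_t)}{\beta(k_t)} \prod_{t \in
T} \frac{1}{\# M(k_t)} .$$
By Lemma \ref{tail}, the number of elements of $\cQ_n$ that are
unstable at some point outside $T_r$ is at most a constant times
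$$ q^{2n} \sum_{\deg t > r} q_t^{-2} = O(q^{2n - r}) .$$
Let $n \to \infty$ and then $r \to \infty$.  By \eqref{maps},
$$ \lim_{n \to \infty} q^{-2n} \# \{ f \in \Mor_n(M;W) \ | \ f|_T = F
\} = \frac{\tau'}{\prod_{t \in T} \# M(k_t)} ,$$
where
$$ \tau' = \kappa \prod_{t \in \P} \frac{\# M(k_t)}{\beta(k_t)} .$$
This product converges to a positive number by \eqref{stableprob},
since $g \ge 2$.

It remains to identify $\tau'$ with \eqref{tam}.  Computing the zeta
function of $C \times \P$ by each of its two projections gives
$$ \prod_{t \in \P} Z_{C \otimes k_t}(z^{\deg t}) = Z_C(z) Z_C(qz) .$$
Dividing by $Z_\P(qz)$ we obtain
$$ \prod_{t \in \P} (1 - (qz)^{\deg t}) Z_{C \otimes k_t}(z^{\deg t}) =
(1 - qz)(1 - q^2 z) Z_C(z) Z_C(qz) .$$
By the Weil bounds the left side converges absolutely for
$|z| < q^{-3/2}$.  Setting $z = q^{-2}$ and using \eqref{siegel} and
\eqref{kappa} gives
$$ \frac{q^{3g-3}}{1 - q^{-1}} \prod_{t \in \P} (1 - q_t^{-1})
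\frac{\beta(k_t)}{q_t^{3g-3}} = q^{3g-3} Z_C(q^{-2}) \rho = \kappa .$$
Hence $\tau' = \tau(M)$.
\end{proof}

\subsection{Intersections of quadrics}

\begin{proof}[Proof of Corollary \ref{quadrics}]
Let $C$ be the curve of genus two over $k$ that parametrizes the
families of planes on the quadrics containing $X$.  The planes form a
$\P^3$-bundle over $C$, and those through a given point of $X$ form a
$\P^1$-sub-bundle.  Over $\ol{k}$, this family of $\P^1$-bundles
identifies $X$ with the moduli space of stable bundles on $C$ of rank
two and fixed determinant of odd degree.  This is the theorem of
\cite{ne}, \cite{nr}; see Desale-Ramanan \cite{dr} for characteristic
different from two.

The Brauer group of a smooth projective curve over a finite field
vanishes.  So the $\P^3$-bundle is the projectivization of a vector
bundle defined over $k$, and the family comes from a rank two
sub-bundle on $C \times X$, also defined over $k$.  Its determinant
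along $C$ is a line bundle $L$ defined over $k$.  The classifying map
$X \to M$ is defined over $k$ and is an isomorphism over $\ol{k}$,
hence an isomorphism.

The anticanonical bundle of $X$ is $\mO(2)$, so $n$ is the usual
degree.  Since $g = 2$, the set $W_0$ is the union of the pencils of
non-split extensions of $LA^{-1}$ by $A$ with $d - 2 \deg A = 1$.  Each
pencil is a gauged map of type $(1,1)$ and degree one, so its image is
a line defined over $k$.  Now apply Theorem \ref{main} with $W$ the
union of the finitely many lines on $X$ defined over $k$.
\end{proof}

\end{document}
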